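\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\setlist[enumerate]{label={\rm(\roman*)}}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem*{Thm*}{Theorem}
\newtheorem*{Prob}{Weak Goldfeld Problem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rk}[Thm]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\pp}{\mathfrak p}
\newcommand{\dd}{\mathfrak d}
\newcommand{\mm}{\mathfrak m}
\newcommand{\rhobar}{\overline\rho}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\GL}{GL}
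\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Li}{Li}

\begin{document}
\title[Weak Goldfeld over totally real fields]{Parity of Fourier coefficients:\\ the weak Goldfeld conjecture over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The odd Fourier coefficients of a modular form have density zero, so proofs of non-vanishing of quadratic twists that count them lose a power of the logarithm. We avoid this loss by using infinitely many forms at once. For half-integral weight eigenforms modulo $2$, we bound the field of determination, and the density of the associated frobenian set, in terms of the residual representation and the number of primes in the level. It follows that if a Hilbert newform of parallel even weight and trivial central character has absolutely irreducible mod-$2$ Galois representation, then at least $1/37$ of its quadratic twists with root number $+1$ have non-zero central value. This holds over every totally real field, and covers all modular elliptic curves whose $2$-division field has group $\mathfrak S_3$. The analytic input is the recent zero-free half-plane for Dedekind $\zeta$-functions.
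\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f=\sum a_nq^n$ be a newform of even weight on $\Gamma_0(N)$ with integer coefficients, and let $\ell$ be a prime. The set
$$S=S_{f,\ell}:=\{n\ge1:\ell\nmid a_n\}$$
has a multiplicative indicator function. Its primes form a \emph{frobenian} set: up to finitely many exceptions, membership is decided by the Frobenius class in a fixed number field, the \emph{field of determination}. If these primes have density $\delta\in(0,1)$, then by Serre \cite{serre} the number of $n\le x$ in $S$ satisfies
\begin{equation}\label{eq:landau}
S(x)\sim \frac{C_S\,x}{\log^{1-\delta}x}.
\end{equation}
Charlton, Medvedovsky and Moree \cite{CMM} compute $C_S$ and the second order term in examples governed by $\mathfrak S_3$ and $\mathfrak S_4$ extensions. One of these is the parity of the coefficients of $X_0(11)$, where $\delta=1/3$.

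A major use of the case $\ell=2$ is to show that $L$-values do not vanish. Goldfeld's conjecture \cite{Goldfeld} predicts that almost all quadratic twists of $f$ with root number $+1$ have non-zero central value. Waldspurger showed that these values are detected by the coefficients of a form of half-integral weight, and an odd coefficient is not zero. This leads to the following result.

\begin{Thm*}[Ono and Skinner \cite{OS}, Ono \cite{Ono}]
There are $\gg X/\log X$ quadratic twists of $f$ by characters of conductor at most $X$ with non-zero central value. If $a_p$ is odd for some $p\nmid 2N$, there are $\gg X/\log^{1-\alpha}X$, for some $\alpha>0$.
\end{Thm*}

The logarithm here has the same origin as that in \eqref{eq:landau}. No single form has a positive proportion of odd coefficients \cite[(4.13)]{serre}.

For elliptic curves over $\Q$, Goldfeld's conjecture has recently been established by combining Smith's work on Selmer groups \cite{Smith,Smith2} with $2$-converse theorems, see \cite{OAG} and Burungale and Tian \cite{BT}. These converse theorems are specific to $\Q$; the one in \cite{BT}, for instance, rests on Kato's Euler system. Smith's method does apply over number fields, but without a converse theorem it says nothing about $L$-values, or about the full Tate--Shafarevich group.

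From now on $K$ is a totally real number field. A \emph{newform} over $K$ will mean a cuspidal automorphic representation $\pi$ of $\PGL_2$ over $K$ that is holomorphic of parallel weight $2k\ge2$. We order the quadratic characters $\chi$ of $K$ by the norm $N(\chi)$ of their conductor, and write $\varepsilon(\pi\otimes\chi)=\pm1$ for the root number. Both signs occur for a positive proportion of $\chi$. By Waldspurger \cite{Wa91} and Friedberg and Hoffstein \cite{FH}, infinitely many of the values $L(\half,\pi\otimes\chi)$ are non-zero.

\begin{Prob}
Show that $L(\half,\pi\otimes\chi)\ne0$ for a positive proportion of the quadratic characters $\chi$ of $K$.
\end{Prob}

Fix an isomorphism $\CC\simeq\overline\Q_2$, and let $\rhobar:\Gal(\overline K/K)\to\SL_2(\overline\FF_2)$ be the semisimple mod-$2$ representation attached to $\pi$. Our main result solves the problem when $\rhobar$ is irreducible for at least one choice of this isomorphism.

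\begin{Thm}\label{main}
Let $\pi$ be a newform over a totally real field $K$, and suppose that $\rhobar$ is irreducible. Then
$$\liminf_{X\to\infty}\ \frac{\#\{\chi: N(\chi)\le X,\ L(\half,\pi\otimes\chi)\ne0\}}{\#\{\chi:N(\chi)\le X,\ \varepsilon(\pi\otimes\chi)=1\}}\ \ge\ \frac1{37}.$$
\end{Thm}

The interest lies in the case $K\ne\Q$, where we know of no earlier result giving a positive proportion for a general class of newforms.

\begin{Cor}\label{elliptic}
Let $E$ be a modular elliptic curve over a totally real field $K$ with $\Gal(K(E[2])/K)\simeq\mathfrak S_3$. Then a positive proportion of the quadratic twists of $E$ have analytic rank $0$. If $[K:\Q]$ is odd or $E$ has a prime of multiplicative reduction, then a positive proportion have analytic rank $0$, finite Mordell--Weil group and finite Tate--Shafarevich group.
\end{Cor}

Modularity is automatic if, for example, $K$ is real quadratic \cite{FLHS}. Without any hypothesis on $\rhobar$ we obtain twists of prime conductor, uniformly in the weight.

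\begin{Thm}\label{primes}
Let $\pi$ be any newform over $K$ with $\varepsilon(\pi)=1$. There are a finite Galois extension $L/K$ and a conjugacy class $\mathcal C\subseteq\Gal(L/K)$ such that, for all but finitely many primes $\pp$ with $\Frob_\pp\in\mathcal C$, some quadratic character $\chi$ of conductor $\pp$ has $L(\half,\pi\otimes\chi)\neq0$. The field $L$ and the finite exceptional set depend only on $\rhobar$ and the primes dividing the level.
\end{Thm}

The proof of Theorem \ref{main} has three steps:
\begin{itemize}
\item For each finite set of primes $\Sigma$ and each square class at $\Sigma$, cut out the corresponding part of Waldspurger's form, rescale it, and reduce it modulo $2$.
\item Show that the resulting Galois representation has image of order $\exp(O(|\Sigma|^2))$, and that the odd prime coefficients fill at least $1/37$ of the primes in the class.
\item Apply the Chebotarev density theorem uniformly, with $\Sigma$ containing all the primes dividing the conductor of $\chi$ except the largest.
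\end{itemize}
Since each form is rescaled separately, we never need to know the $2$-adic valuation of an $L$-value. No Selmer group or Euler system occurs.

The reduction to integral weight by means of the theta series is due to Serre \cite[(4.13)]{serre}, and its use for non-vanishing to Ono and Skinner \cite{OS,Ono}. The $2$-adic properties of half-integral weight forms also feature in \cite{BT} and in Xue \cite{Xue}, and we claim no novelty for the congruence between Hecke operators in \eqref{eq:square}. The new ingredient is the second step, Proposition \ref{group}.

We do not reach the full conjecture. Nor do we treat non-parallel weights, or obtain a positive proportion for reducible $\rhobar$. The third step uses Theorem \ref{qrh}, which at present is available in preprint form; Theorem \ref{primes} is independent of it.

The results that we quote are collected in Section \ref{sec:prelim}. The first step is carried out in Section \ref{sec:parity}, and Theorem \ref{primes} is deduced in Section \ref{sec:primes}. In Section \ref{sec:general} we prove Theorem \ref{main} in a more general form, with local conditions (Theorem \ref{general}).

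\section{Preliminaries}\label{sec:prelim}

Let $\A$ and $\A_f$ be the adeles and the finite adeles of $K$, let $\OO_v$ be the ring of integers of $K_v$, and put $\widehat\OO=\prod_v\OO_v$. The standard additive character $\psi$ of $K\backslash\A$ is $e^{2\pi ix}$ at the real places. For a prime $\pp$ we let $\varpi=\varpi_\pp$ be a uniformizer, viewed as an idele. We write $D\succ0$ if $D\in K$ is totally positive, and $\chi_D$ for the character of $K(\sqrt D)/K$. For a finite set $\Sigma$ of primes, $G_\Sigma$ is the Galois group of the maximal extension of $K$ unramified outside $\Sigma$ and infinity. The Hecke eigenvalues of $\pi$ are denoted by $a_\pp$, so that $\tr\rhobar(\Frob_\pp)=\bar a_\pp$.

\subsection{Dedekind \texorpdfstring{$\zeta$}{zeta}-functions}
Following the method of \cite{OAQ}, Cureton and Thorner proved the next theorem. Liu \cite{Liu} has replaced $31/32$ by a number below $7/8$; any constant less than $1$ would do for us.

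\begin{Thm}[{\cite[Theorem 1.1]{CT}, \cite{Liu}}]\label{qrh}
For every number field $L$, the function $\zeta_L(s)$ has no zero with $\Re(s)>31/32$.
\end{Thm}

Let $L/K$ be Galois with group $G$, let $\mathcal C\subseteq G$ be a union of conjugacy classes, and put $n_L=[L:\Q]$. Using Theorem \ref{qrh} in place of GRH in the explicit formula of Lagarias and Odlyzko \cite[\S\S7, 9]{LO} (see also \cite[Theorem 1.1]{FSW}) gives, with room to spare,
\begin{equation}\label{eq:cheb}
\#\{\pp:N\pp\le x,\ \Frob_\pp\in\mathcal C\}=\frac{|\mathcal C|}{|G|}\Li(x)+O\big(x^{39/40}\,n_L^2\log|2d_L|\big)
\end{equation}
for $x\ge2$, with an absolute implied constant. For the discriminant we have \cite[\S1]{serreIHES}
\begin{equation}\label{eq:disc}
\log|d_L|\le n_L\sum_{p\mid d_L}\log(p\,n_L).
\end{equation}

\subsection{Forms of integral weight}
Let $\Sigma$ contain the primes dividing $2$ and the different. Let $\KK\subset\GL_2(\widehat\OO)$ be a principal congruence subgroup whose level is supported on $\Sigma$, and let $\omega$ be a Hecke character of finite order unramified outside $\Sigma$. A holomorphic cusp form $\Phi$ on $\GL_2(\A)$ of parallel weight $k+1\ge2$, level $\KK$ and central character $\omega$ has an expansion
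$$\Phi\begin{pmatrix}y&x\\0&1\end{pmatrix}=|y|^{(k+1)/2}\sum_{D\succ0}C(Dy_f)\,e^{-2\pi\Tr(Dy_\infty)}\psi(Dx)\qquad(y_\infty\succ0).$$
The function $C$ on $\A_f^\times$ is invariant under $\det\KK$, and $C(y)=0$ unless $y$ is integral outside $\Sigma$. We need three standard facts.
\begin{itemize}
\item {\bf Bounded denominators} \cite{Rapoport,Sh78}: the values of $C$ lie in a finitely generated subgroup of $\CC$.
\item {\bf Hecke operators} \cite{Sh78}: the $T_\pp$ with $\pp\notin\Sigma$ are simultaneously diagonalizable, with eigenvalues in the ring of integers of a number field. For $y$ integral at $\pp$,
\begin{equation}\label{eq:hecke}
(T_\pp C)(y)=C(\varpi y)+\omega(\varpi)N\pp^{k}\,C(y/\varpi).
\end{equation}
\item {\bf Galois representations} \cite{Carayol86,Taylor}: for each system of eigenvalues there is a continuous representation $G_\Sigma\to\GL_2(\overline\Q_2)$ in which $\Frob_\pp$ has trace the eigenvalue of $T_\pp$ and determinant $\omega(\varpi)N\pp^k$.
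\end{itemize}

\subsection{Forms of half-integral weight}
Let $\Mp_2(\A)$ be the metaplectic double cover of $\SL_2(\A)$. We use the following form of Waldspurger's theorem; see \cite{BM} for a summary. The representation $\tilde\pi$ is the tensor product of the local $\psi$-theta lifts of the $\pi_v$.

\begin{Thm}[Waldspurger \cite{Wa80,Wa91}]\label{wald}
If $\varepsilon(\pi)=1$, there is an irreducible genuine cuspidal representation $\tilde\pi=\otimes\tilde\pi_v$ of $\Mp_2(\A)$ with the following properties.
\begin{enumerate}
\item For real $v$, $\tilde\pi_v$ is the holomorphic discrete series of weight $k+\half$.
\item Every $\tilde\pi_v$ has a non-zero Whittaker functional for $\psi_v$. If $\pi_v$ is a principal series, then $\tilde\pi_v$ is the principal series with the same parameter, and has one for every non-trivial character of $K_v$.
\item If a form in $\tilde\pi$ has a non-zero Fourier coefficient along $x\mapsto\psi(Dx)$, then $L(\half,\pi\otimes\chi_D)\ne0$.
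\end{enumerate}
\end{Thm}

Let $n(x)$ be the canonical lift of $\begin{psmallmatrix}1&x\\0&1\end{psmallmatrix}$, and fix lifts $m(y)$ of $\begin{psmallmatrix}y&0\\0&1/y\end{psmallmatrix}$. A form $\varphi\in\tilde\pi$ of lowest weight has an expansion
$$\varphi\big(n(x)m(y)\big)=|y|^{k+1/2}\sum_{D\succ0}c(D,y_f)\,e^{-2\pi\Tr(Dy_\infty^2)}\psi(Dx)\qquad(y_\infty\succ0),$$
which determines it, by strong approximation. Suppose that $\pp$ does not divide $2$, the level or the different, and that $\varphi$ is spherical at $\pp$. Then $c(D,y)=0$ unless $Dy^2$ is integral at $\pp$, and in that case
\begin{equation}\label{eq:shimura}
a_\pp\,c(D,y)=\zeta_1\,c(D,\varpi y)+\zeta_2\Big(\frac{Dy^2}{\pp}\Big)N\pp^{k-1}c(D,y)+\zeta_3\,N\pp^{2k-1}c(D,y/\varpi).
\end{equation}
This is Shimura's formula for $T_{\pp^2}$ (\cite[Theorem 1.7]{Sh73}, \cite[\S5]{Sh87}). The $\zeta_i$ are eighth roots of unity, whose values will not matter.

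Finally, the standard theta function $\theta$ on $\Mp_2(\A)$ has weight $\half$ and is spherical at the odd primes not dividing the different. With $\gamma(y)$ an eighth root of unity,
$$\theta\big(n(x)m(y)\big)=\gamma(y)\,|y|^{1/2}\sum_{b\in K,\ by_f\in\widehat\OO}e^{-2\pi\Tr(b^2y_\infty^2)}\psi(b^2x).$$

\subsection{Root numbers}
If $\pi_v$ is a principal series, twisting by a quadratic character $\chi_v$ multiplies its root number by $\chi_v(-1)$. Let $V$ be a finite set of places containing all those where $\pi_v$ is square-integrable, and so all real places. As $\prod_v\chi_v(-1)=1$, we get
\begin{equation}\label{eq:root}
\varepsilon(\pi\otimes\chi)=\varepsilon(\pi)\prod_{v\in V}\chi_v(-1)\frac{\varepsilon(\pi_v\otimes\chi_v)}{\varepsilon(\pi_v)}.
\end{equation}
The factor at a real place is $\chi_v(-1)$. The number of $\chi$ with $N(\chi)\le X$ and prescribed components at $V$ is asymptotic to a positive constant times $X$, see for example \cite{Wood}.

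\section{The parity of the Fourier coefficients in half-integral weight}\label{sec:parity}

Let $\Sigma$ be a finite set of primes, let $\xi=(\xi_v)\in\prod_{v\in\Sigma}K_v^\times$, and let $\mathfrak n$ be a squarefree ideal prime to $\Sigma$. We say that $D\in K^\times$ has \emph{type} $(\xi,\mathfrak n)$ if $D\succ0$, if $D\in\xi_vK_v^{\times2}$ for all $v\in\Sigma$, and if the primes outside $\Sigma$ at which $D$ has odd valuation are those dividing $\mathfrak n$.

Our sets $\Sigma$ will contain the primes above $2$ and generate the class group. Then
\begin{equation}\label{eq:unique}
\text{every $D$ of type $(1,1)$ is a square,}
\end{equation}
because $K(\sqrt D)/K$ is unramified everywhere and split at $\Sigma$. In particular, $\chi_D$ is determined by the type of $D$.

\begin{Prop}\label{key}
Suppose that $\varepsilon(\pi)=1$. There is a finite set of primes $\Sigma_0$, depending only on $K$ and the primes dividing the level, with the following property. Let $\Sigma\supseteq\Sigma_0$ be finite, and let $\xi$ satisfy $\xi_v=1$ whenever $\pi_v$ is square-integrable. Then there are a finite field $\FF\subset\overline\FF_2$, a finite commutative $\FF$-algebra $A$, a non-zero linear form $\Lambda:A\to\FF$, and a continuous class function $t:G_\Sigma\to A$ whose values generate $A$, such that:
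\begin{enumerate}
\item We have $t(1)=0$, and for all $\sigma,\tau\in G_\Sigma$,
$$t(\sigma)t(\tau)=t(\sigma\tau)+t(\sigma\tau^{-1}),\qquad t(\sigma)^2=\tr\rhobar(\sigma).$$
\item If $\pp\notin\Sigma$ and $\Lambda(t(\Frob_\pp))\ne0$, then there is a $D$ of type $(\xi,\pp)$ with $L(\half,\pi\otimes\chi_D)\ne0$. If $\Lambda(1)\ne0$, then there is a $D$ of type $(\xi,1)$.
\item If $\rhobar$ is irreducible, then $t$ is the trace of a continuous representation $\rho:G_\Sigma\to\SL_2(A)$.
\end{enumerate}
\end{Prop}

Squaring is a ring endomorphism of $A$, and by (i) its image is $\FF$. Hence $A$ is local with residue field $\FF$, and its maximal ideal $\mm$ satisfies
\begin{equation}\label{eq:nil}
x^2=0\qquad\text{for every }x\in\mm.
\end{equation}
Also by (i), the $\FF$-span $J$ of the values of $t$ is an ideal, and $A=\FF+J$. If $\rhobar$ is irreducible, then $\tr\rhobar\ne0$, so that $J$ contains a unit and $J=A$.

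The rest of this section is the proof of Proposition \ref{key}.

\subsection{The central character}
For $\varphi\in\tilde\pi$, the product $\varphi\theta$ is a function on $\SL_2(K)\backslash\SL_2(\A)$. The center $\mu_2(\A)$ acts on it by a character $\omega_0$ of $\mu_2(\A)/\{\pm1\}$ that does not depend on $\varphi$. The component of $\omega_0$ at a prime not dividing $2$, the level or the different is trivial. So only finitely many $\omega_0$ can occur once the primes dividing the level are given.

As $K$ is totally real, the identity component of $\A^\times/K^\times$ is torsion-free \cite[Chp.\,IX]{AT}. Thus $\mu_2(\A)/\{\pm1\}$ is a closed subgroup of the profinite group of components, and $\omega_0$ extends to a Hecke character of finite order. Taking the $2$-primary part, we get an extension $\omega$ whose order is a power of $2$.

Choose such an $\omega$ for each possible $\omega_0$. Let $\Sigma_0$ be a finite set that generates the class group and contains the primes dividing $2$, the level, the different and the conductors of these characters.

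\subsection{A form supported on one square class}
Let $v\in\Sigma$. By Theorem \ref{wald}(ii), $\tilde\pi_v$ has a Whittaker functional for $\psi_v(\xi_vx)$, which is non-zero on some vector $\varphi'_v$. For a large integer $j$, let $\varphi_v$ be the average of $\psi_v(-\xi_vx)\,\tilde\pi_v(n(x))\varphi_v'$ over $x\in\varpi_v^{-j}\OO_v$. The functional takes the same value on $\varphi_v$ as on $\varphi_v'$, so $\varphi_v\ne0$. Complete these vectors to a non-zero form $\varphi\in\tilde\pi$, spherical outside $\Sigma$ and of lowest weight at infinity.

Right translation by $n(x)$ with $x\in\varpi_v^{-j}\OO_v$ multiplies $\varphi$ by $\psi_v(\xi_vx)$, and it multiplies $c(D,y)$ by $\psi_v(Dy_v^2x)$. So if $c(D,y)\ne0$, then $Dy_v^2$ is close to $\xi_v$. Together with Theorem \ref{wald}(iii) this gives
\begin{equation}\label{eq:support}
c(D,y)\ne0\quad\Longrightarrow\quad D\in\xi_vK_v^{\times2}\ \text{ for all }v\in\Sigma,\quad\text{and}\quad L(\half,\pi\otimes\chi_D)\ne0.
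\end{equation}

\subsection{Passing to integral weight}
The product $h=\varphi\theta$ is a holomorphic cusp form of weight $k+1$ on $\SL_2(\A)$. We extend it to $\GL_2(\A)$. Let $\KK$ be the principal congruence subgroup of level $\prod_{\pp\in\Sigma}\pp^e$, with $e$ large in terms of $h$ and $\omega$, and put $U=\det\KK$. On the open subgroup
$$\GL_2(K)\,\A^\times\SL_2(\A)\,\KK={\det}^{-1}\big(K^\times\A^{\times2}U\big)$$
define
$$\Phi(gzs\kappa)=\omega(z)h(s)\qquad\big(g\in\GL_2(K),\ z\in\A^\times,\ s\in\SL_2(\A),\ \kappa\in\KK\big),$$
and put $\Phi=0$ elsewhere.

For this to be well defined, we need $h(s')=\omega(z)h(s)$ whenever $s'=gzs\kappa$ lies in $\SL_2(\A)$. In that case $\det g=z^{-2}\det\kappa^{-1}$ has type $(1,1)$, so $\det g=b^2$ with $b\in K^\times$ by \eqref{eq:unique}. Replacing $(g,z)$ by $(g/b,bz)$, we may assume that $\det g=1$. Then $z^2\det\kappa=1$. Hence $z=\epsilon u$, where $\epsilon\in\mu_2(\A)$, and $u\in\widehat\OO^\times$ is close to $1$ at $\Sigma$. The element $u\kappa\in\SL_2(\widehat\OO)$ is close to $1$ at $\Sigma$, so it fixes $h$. Also $\omega(u)=1$. Therefore $h(s')=\omega_0(\epsilon)h(s)=\omega(z)h(s)$, as required.

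The function $\Phi$ is left invariant under $\GL_2(K)$, right invariant under $\KK$, and has central character $\omega$. Like $h$, it is cuspidal and holomorphic of weight $k+1$. Its coefficient function $C$ vanishes except at the ideles $Dy^2u$ with $D\succ0$, $y\in\A_f^\times$ and $u\in U$. Multiplying the expansions of $\varphi$ and $\theta$, we find
\begin{equation}\label{eq:product}
C(Dy^2u)=\omega(y)\gamma(y)\sum_{b\in K,\ by\in\widehat\OO}c(D-b^2,y),
\end{equation}
where only the finitely many terms with $D-b^2\succ0$ occur.

\subsection{Reduction modulo 2}
For fixed $y$, the $D$ with $c(D,y)\ne0$ lie in a lattice. The term $b=0$ allows us to solve \eqref{eq:product} for $c(D,y)$, by induction on $\Tr D$. So all the $c(D,y)$, like the values of $C$, lie in one finitely generated subgroup of $\CC\simeq\overline\Q_2$.

After rescaling $\varphi$, we may thus assume that they lie in the ring of integers $R$ of a finite extension of $\Q_2$, and that one of them is a unit. We take $R$ large enough to contain the $a_\pp$, the roots of unity above, and the matrix entries of the Galois representations attached to the space containing $\Phi$. Let $\FF$ be its residue field, and denote reduction by a bar.

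Every root of unity of $2$-power order reduces to $1$, and so does $N\pp$ for $\pp\notin\Sigma$. In \eqref{eq:product} the terms $\pm b\neq0$ are equal. Hence
\begin{equation}\label{eq:cong}
\overline C(Dy^2u)=\bar c(D,y),
\end{equation}
and in particular $\overline C\ne0$.

Let $\TT$ be the $R$-algebra generated by the $T_\pp$, $\pp\notin\Sigma$, acting on the space containing $\Phi$. By \eqref{eq:hecke}, it acts on the reductions of the forms with coefficients in $R$. Let $A$ be the quotient of $\TT$ by the annihilator of $\overline C$. This is a finite $\FF$-algebra.

Let $y$ be integral at $\pp$. Put $\eta=1$ if $y$ is a unit at $\pp$, and $\eta=0$ otherwise. Applying \eqref{eq:hecke} twice gives, in characteristic $2$,
$$(T_\pp^2\overline C)(y)=\overline C(\varpi^2y)+\eta\,\overline C(y)+\overline C(y/\varpi^2).$$
If $y$ is one of the ideles in \eqref{eq:cong}, the right side is $\bar a_\pp\overline C(y)$ by \eqref{eq:shimura}. If it is not, all three values of $\overline C$ vanish. We conclude that
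\begin{equation}\label{eq:square}
T_\pp^2=\bar a_\pp\quad\text{in }A,\qquad\text{for all }\pp\notin\Sigma.
\end{equation}

Choose an idele at which $\overline C$ is non-zero, and let $y_0$ be its $\Sigma$-part. Define
$$\Lambda(T)=(T\overline C)(y_0)\qquad(T\in A).$$
By \eqref{eq:hecke} and induction, the value of $\overline C$ at any idele with $\Sigma$-part $y_0$ is a value of $\Lambda$. Thus $\Lambda\ne0$. If $\Lambda(T_\pp)=\overline C(\varpi y_0)$ is non-zero, then $\varpi y_0=Dy^2u$ with $c(D,y)\ne0$. By \eqref{eq:support}, $D$ has type $(\xi,\pp)$ and $L(\half,\pi\otimes\chi_D)\ne0$. In the same way, $\Lambda(1)\neq0$ yields a $D$ of type $(\xi,1)$.

\subsection{The Galois representation}
The algebra $\TT$ embeds in a product of copies of $R$, one for each system of eigenvalues. By the Chebotarev density theorem, the traces of the corresponding Galois representations define a continuous function $G_\Sigma\to\TT$ sending $\Frob_\pp$ to $T_\pp$. Let $t$ be its image in $A$. Part (ii) is then what we have just shown.

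The representations have a common determinant, which reduces to $1$. So the first identity in (i) follows from the Cayley--Hamilton theorem. The second holds on Frobenius elements by \eqref{eq:square}, and hence everywhere.

Finally, $A$ is a quotient of one of the local factors of $\TT$. By (i), the semisimple residual representation of this factor becomes $\rhobar$ when its matrix entries are squared. If $\rhobar$ is irreducible, Carayol's theorem \cite[Th\'eor\`eme 2]{Carayol94} gives a representation over this local factor with the given traces and determinant. Its image over $A$ is the representation $\rho$ in (iii). \qed

\section{Twists of prime conductor}\label{sec:primes}

As a first application we prove Theorem \ref{primes}. Fix a prime $\mathfrak q\notin\Sigma_0$ and take $\Sigma=\Sigma_0\cup\{\mathfrak q\}$. Let $\xi_v=1$ for $v\in\Sigma_0$, and let $\xi_{\mathfrak q}$ be a non-square unit. By \eqref{eq:unique}, applied to $\Sigma_0$, there is no $D$ of type $(\xi,1)$. Hence $\Lambda(1)=0$. As $A=\FF+J$ and $\Lambda\ne0$, the class function $\Lambda\circ t$ is not identically zero. If $D$ has type $(\xi,\pp)$, then $\chi_D$ has conductor $\pp$. By Proposition \ref{key}(ii), it remains to bound the field of determination of $t$.

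Let $M$ be the field cut out by $\rhobar$, and let $\tau\in G_\Sigma$ fix $M$. By Proposition \ref{key}(i) we have $t(\tau^2)=t(\tau)^2=\tr\rhobar(\tau)=0$, and so
$$t(\sigma\tau^4)+t(\sigma)=t(\sigma\tau^2)\,t(\tau^2)=0\qquad\text{for all }\sigma\in G_\Sigma.$$
Thus $t$ factors through $\Gal(L/K)$, where $L$ is the maximal Galois extension of $M$ of exponent dividing $4$ that is unramified outside $\Sigma$ and infinity. Only finitely many quadratic extensions of $M$ lie in $L$, so the pro-$2$ group $\Gal(L/M)$ is topologically finitely generated. A finitely generated group of exponent $4$ is finite (Sanov \cite{Sanov}). So $L$ is a number field, and it depends only on $\rhobar$ and $\Sigma$. \qed

\section{General theorem}\label{sec:general}

Let $V$ be a finite set of places containing all those where $\pi_v$ is square-integrable. Let $\chi_0$ be a quadratic or trivial character with $\varepsilon(\pi\otimes\chi_0)=1$. Write $\mathcal F(X)$ for the set of quadratic characters $\chi$ with $N(\chi)\le X$ that agree with $\chi_0$ at every place of $V$.

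\begin{Thm}\label{general}
If $\rhobar$ is irreducible, then as $X\to\infty$,
$$\#\{\chi\in\mathcal F(X):L(\half,\pi\otimes\chi)\ne0\}\ge\Big(\frac1{37}+o(1)\Big)\,|\mathcal F(X)|.$$
\end{Thm}

By \eqref{eq:root}, the characters with root number $+1$ form a finite disjoint union of such families, so Theorem \ref{main} follows.

For Corollary \ref{elliptic}, let $V$ contain the primes of bad reduction. Take $\chi_0$ trivial at the finite places of $V$, and use a real place to make the root number $+1$. Multiplicative reduction is preserved in this family. For a twist with non-zero central value, the finiteness of the two groups is then the theorem of Kolyvagin and Logachev in the form proved by Zhang \cite[Theorem A]{Zhang}, which requires that $[K:\Q]$ be odd or that some prime divide the level exactly once.

The proof of Theorem \ref{general} depends on the following statement about finite groups, established in Section \ref{sec:lemmas}. The essential point is that the bound in (ii) does not involve the size of $A$.

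\begin{Prop}\label{group}
Let $\FF$ be a finite field of characteristic $2$, and $A$ a finite local commutative $\FF$-algebra with residue field $\FF$ satisfying \eqref{eq:nil}. Let $H\subseteq\SL_2(A)$ be a subgroup whose image $\overline H\subseteq\SL_2(\FF)$ is absolutely irreducible and whose traces span $A$. Let $\Gamma$ be the kernel of $H\to\overline H$.
\begin{enumerate}
\item We have $|\Gamma|\le2^{s(s+3)/2}$, where $s=\dim\Hom(\Gamma,\FF_2)$.
\item For every non-zero linear form $\Lambda:A\to\FF$,
$$\frac{\#\{g\in H:\Lambda(\tr g)\ne0\}}{|H|}\ge\frac1{37\,|\Hom(H,\FF_2)|}.$$
\end{enumerate}
\end{Prop}

\begin{proof}[Proof of Theorem \ref{general}]
We apply Proposition \ref{key} to $\pi\otimes\chi_0$, which has the same $\rhobar$ as $\pi$. Enlarge its set $\Sigma_0$ to include the primes in $V$ and those where $\chi_0$ is ramified. Implied constants may depend on these fixed data.

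Every $\chi\in\mathcal F(X)$ equals $\chi_0\chi_D$, where $D\succ0$ is a square at the places of $V$. Let $\dd$ be the part of the conductor of $\chi$ prime to $\Sigma_0$. It is squarefree, and by \eqref{eq:unique} each $\dd$ comes from $O(1)$ characters.

Put $Y=\exp((\log X)^{3/4})$, and let $\nu(\dd)$ be the number of prime factors of $\dd$. We discard those $\chi$ for which $\nu(\dd)>(\log X)^{1/3}$, and those for which all prime factors of $\dd$ have norm at most $Y$. The elementary estimates
$$\sum_{N\dd\le X}\nu(\dd)\ll X\log\log X,\qquad\sum_{N\dd\le X}\ \sum_{\pp\mid\dd,\ N\pp\le Y}\log N\pp\ll X\log Y$$
show that only $o(X)$ characters are discarded. (For the second kind, there are $O(\sqrt X)$ with $N\dd\le\sqrt X$, and each of the others contributes at least $\half\log X$.)

Fix a total order on the primes that refines the order by norm. For each remaining $\chi$, write $\dd=\dd_0\pp$, where $\pp$ is the largest prime factor. Let $\Sigma$ consist of $\Sigma_0$ and the primes dividing $\dd_0$, and let $\xi$ represent the square class of $D$ at $\Sigma$, with $\xi_v=1$ for $v\in V$. Then $D$ has type $(\xi,\pp)$. We sort the characters into \emph{fibres} according to $\Sigma$ and this square class. There are $O(2^{\nu(\dd_0)})$ fibres for each $\dd_0$.

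Fix a non-empty fibre. The $\Sigma$-part of the conductor is constant on it. By \eqref{eq:unique}, its members correspond bijectively to the primes $\pp$ in a certain interval $\mathcal I$ for which an element of type $(\xi,\pp)$ exists. Up to $O(1)$ primes, $\mathcal I$ is given by $x'<N\pp\le x$, where $Y\le x'\le x\le X/N\dd_0$. Put
$$\mathcal L=\Li(x)-\Li(x'),\qquad 2^r=|\Hom(G_\Sigma,\FF_2)|.$$

Let $L_1$ be the compositum of the quadratic extensions $K(\sqrt a)$ unramified outside $\Sigma$ and infinity. It has degree $2^r$ over $K$. If $D$ has type $(\xi,\pp)$, Hilbert reciprocity gives
$$\chi_a(\Frob_\pp)=\prod_{v\in\Sigma}(a,\xi_v)_v$$
for every such $a$. So all the primes of the fibre have the same Frobenius element in $\Gal(L_1/K)$.

Let $\rho$ and $\Lambda$ be given by Proposition \ref{key} for $(\Sigma,\xi)$. Let $L_2$ be the field cut out by $\rho$, and put $H=\rho(G_\Sigma)$. The hypotheses of Proposition \ref{group} hold, and the reduction of $\rho$ cuts out the same field $M$ as $\rhobar$. By Kummer theory and the unit theorem, the fixed field $M$ has $2^{O(|\Sigma|)}$ quadratic extensions unramified outside $\Sigma$ and infinity. So $s\ll|\Sigma|$, and likewise $r\ll|\Sigma|$. Since $|\Sigma|\ll(\log X)^{1/3}$, Proposition \ref{group}(i) and \eqref{eq:disc} give
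$$n_{L_i}^2\log|2d_{L_i}|\le\exp\big(O((\log X)^{2/3})\big)=Y^{o(1)}\qquad(i=1,2),$$
uniformly over all fibres. The error term in \eqref{eq:cheb} is therefore $O(xY^{-1/50})$ for both fields.

Applying \eqref{eq:cheb} to $L_1$, we see that the fibre has at most
$$2^{-r}\mathcal L+O(xY^{-1/50})$$
members. On the other hand, every $\pp\in\mathcal I$ with $\Lambda(\tr\rho(\Frob_\pp))\ne0$ gives a member with non-zero central value, by Proposition \ref{key}(ii). By Proposition \ref{group}(ii), and \eqref{eq:cheb} applied to $L_2$, there are at least
$$\frac{2^{-r}}{37}\,\mathcal L+O(xY^{-1/50})$$
such primes. So at least $1/37$ of each fibre has non-zero central value, up to the error terms. Summed over all fibres, these are
$$\ll XY^{-1/50}\sum_{N\dd_0\le X}\frac{2^{\nu(\dd_0)}}{N\dd_0}\ll XY^{-1/50}\log^2X=o(X).$$
As $|\mathcal F(X)|\gg X$, the theorem follows.
\end{proof}

\subsection{Representation-theory lemmas}\label{sec:lemmas}
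We keep the notation of Proposition \ref{group}. The subring of $M_2(\FF)$ generated by $\overline H$ spans $M_2(\FF)$ over $\FF$. It is therefore simple, and by the theorems of Wedderburn and Skolem--Noether it is conjugate to $M_2(\FF_0)$ for a subfield $\FF_0\subseteq\FF$. After conjugating $H$ by an element of $\GL_2(\FF)$, we assume that it equals $M_2(\FF_0)$.

\begin{Lem}\label{structure}
The square of every element of $\Gamma$ is a scalar of order at most $2$. Moreover, there is an additive subgroup $W\subseteq\mm$ such that:
\begin{enumerate}
\item $H$ contains the scalar $1+ww'$ for all $w,w'\in W$;
\item modulo the ideal $I=WA$, every element of $\Gamma$ is a scalar of order at most $2$.
\end{enumerate}
\end{Lem}

\begin{proof}
For $x,y\in\mm$ put $u^+(x)=\begin{psmallmatrix}1&x\\0&1\end{psmallmatrix}$ and $u^-(y)=\begin{psmallmatrix}1&0\\y&1\end{psmallmatrix}$. Since $x^2=y^2=0$,
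\begin{equation}\label{eq:heis}
u^+(x)\,u^-(y)=(1+xy)\,u^-(y)\,u^+(x).
\end{equation}
Let $g=\begin{psmallmatrix}a&b\\c&d\end{psmallmatrix}\in\SL_2(A)$ be congruent to $1$ modulo $\mm$. Then $a^2=1$ and $d=a(1+bc)$, so that
\begin{equation}\label{eq:coords}
g=a\,u^-(y)\,u^+(x),\qquad\text{where }x=ab,\quad y=ac.
\end{equation}
Define $\beta(g)$ to be the column vector $(x,y)$. By \eqref{eq:heis}, $\beta$ is a homomorphism to $\mm\times\mm$, and
\begin{equation}\label{eq:gsq}
g^2=1+xy.
\end{equation}
This proves the first claim.

Let $h=(h_{ij})\in\SL_2(\FF)$. Direct computation gives
$$\beta\big(hu^+(x)h^{-1}\big)=(h_{11}^2x,\,h_{21}^2x),\qquad \beta\big(hu^-(y)h^{-1}\big)=(h_{12}^2y,\,h_{22}^2y).$$
Thus conjugation by $h$ acts on $\beta$ through the matrix $(h_{ij}^2)$. Conjugation by a matrix congruent to $1$ acts trivially, as $\beta$ is a homomorphism to an abelian group. Since $\Gamma$ is normal in $H$, the group $\beta(\Gamma)$ is stable under the ring generated by the matrices $(h_{ij}^2)$ with $h\in\overline H$.

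Squaring the entries is a ring automorphism of $M_2(\FF_0)$, so this ring is $M_2(\FF_0)$. It contains the four matrix units, whence $\beta(\Gamma)=W\times W$ for a subgroup $W\subseteq\mm$. Now (i) follows from \eqref{eq:gsq}, and (ii) from \eqref{eq:coords}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{group}]
By Lemma \ref{structure}, $\Gamma$ is a $2$-group whose Frattini subgroup is central and elementary abelian. The group $\Gamma$ has $s$ generators, and its Frattini subgroup is generated by their $s(s+1)/2$ squares and commutators. This proves (i).

For (ii), let $2^r=|\Hom(H,\FF_2)|$, and let $w_1,\dots,w_d$ be an $\FF_2$-basis of $W$. Among the products $w$ of an even number of distinct $w_i$ with $\Lambda(wA)\ne0$, choose one with the most factors. The empty product is allowed, so there is one. After renumbering, $w=w_1\cdots w_{2m}$. Each $ww_iw_j$ is either zero or a longer product of the same kind, so
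\begin{equation}\label{eq:top}
\Lambda(wI^2)=0.
\end{equation}
Define $F(g)=\Lambda(w\tr g)$ for $g\in H$. As the traces span $A$, there is a $g_0$ with $F(g_0)\ne0$. We claim that
\begin{equation}\label{eq:claim}
\#\{g\in H:F(g)\ne0\}\ge\frac3{32}\,2^{-r}|H|.
\end{equation}

Let $P\subseteq\Gamma$ be the kernel of $H\to\SL_2(A/I)$. For fixed $g$, the map
$$P\to\FF,\qquad p\mapsto F(gp)-F(g)=\Lambda\big(w\tr(g(p-1))\big)$$
is a homomorphism, by \eqref{eq:top}. So if $F$ is non-zero somewhere on a coset of $P$, it is non-zero on at least half of that coset.

Next we count such cosets. Let $o$ be the number of elements of odd order in $\overline H$. Each non-trivial one lifts to an element $\tau\in H$ of odd order. Then $\tau=\tau_1^2$ for some $\tau_1\in H$, so $\tr\tau=(\tr\tau_1)^2$ lies in $\FF$. It is non-zero, since otherwise $\tau^2=1$. From $\tau+\tau^{-1}=\tr\tau$ we get
$$F(g_0\tau)+F(g_0\tau^{-1})=(\tr\tau)\,F(g_0)\ne0.$$
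Hence $F$ is non-zero at one of $g_0\tau^{\pm1}$. The image in $\overline H$ of the support of $F$ thus has at least $(o+1)/2$ elements. It follows that $F$ is non-zero on at least $o|P|/4$ elements of $H$.

It remains to bound the index of $P$. By Lemma \ref{structure}(ii), $\Gamma/P$ is an elementary abelian central subgroup of $H/P$. Put $h^i=\dim H^i(\overline H,\FF_2)$. The inflation-restriction sequence
$$0\to H^1(\overline H,\FF_2)\to H^1(H/P,\FF_2)\to\Hom(\Gamma/P,\FF_2)\to H^2(\overline H,\FF_2)$$
gives $|\Gamma/P|\le2^{r-h^1+h^2}$. So the proportion of $g$ with $F(g)\ne0$ is at least
$$\frac{o}{4|\overline H|}\,2^{h^1-h^2}\,2^{-r}.$$
By Dickson's classification \cite[II.8.27]{Huppert} there are two cases.
\begin{itemize}
\item $\overline H$ is dihedral of order twice an odd number. Then $o=|\overline H|/2$ and $h^1=h^2=1$. The proportion is at least $\frac18\,2^{-r}$.
\item $\overline H\simeq\SL_2(\FF_q)$, where $q\ge4$ is a power of $2$. The elements of even order are the $q^2-1$ involutions, so $o\ge\frac34|\overline H|$. The group is perfect and its Schur multiplier has order at most $2$ \cite[V.25.7]{Huppert}, so $h^1=0$ and $h^2\le1$. The proportion is at least $\frac3{32}\,2^{-r}$.
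\end{itemize}
This proves \eqref{eq:claim}.

Now choose $g\in H$ and $x_{ij}\in\FF_2$, for $1\le i<j\le d$, independently and uniformly at random. Put $z=\prod_{i<j}(1+x_{ij}w_iw_j)$. By Lemma \ref{structure}(i), $z$ is a scalar in $H$, so $gz$ is uniformly distributed in $H$. If $F(g)\ne0$, the linear form $\mu(a)=\Lambda(a\tr g)$ satisfies the hypotheses of Lemma \ref{matrix} below, by \eqref{eq:top}. As $\Lambda(\tr gz)=\mu(z)$, the probability that $\Lambda(\tr gz)\ne0$ is at least
\[
0.2887\cdot\frac3{32}\,2^{-r}>\frac{2^{-r}}{37}.\qedhere
\]
\end{proof}

\subsection{A lemma on random alternating matrices}

\begin{Lem}\label{matrix}
Let $A$ be a commutative algebra over a field $\FF$ of characteristic $2$. Let $w_1,\dots,w_d\in A$ have square zero, and let $I$ be the ideal they generate. Suppose that $0\le2m\le d$, and that a linear form $\mu:A\to\FF$ satisfies
$$\mu(w_1\cdots w_{2m})\ne0,\qquad\mu(w_1\cdots w_{2m}I^2)=0.$$
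If the $x_{ij}\in\FF_2$, $i<j$, are independent and uniform, then
$$\mu\Big(\prod_{i<j}(1+x_{ij}w_iw_j)\Big)\ne0$$
with probability at least $\prod_{n\ge1}(1-2^{-n})>0.2887$.
\end{Lem}

\begin{proof}
Write $w_B=\prod_{b\in B}w_b$ and $z_n=\prod_{n<i<j}(1+x_{ij}w_iw_j)$. For $0\le n\le m$, let $E_n$ be the event that
\begin{equation}\label{eq:event}
\mu(w_1\cdots w_n\,w_B\,z_n)\ne0\quad\text{for some }B\subseteq\{n+1,\dots,d\}\text{ with }|B|=n.
\end{equation}
It depends only on the $x_{ij}$ with $i>n$. We must bound the probability of $E_0$. Since $z_m\in1+I^2$, the event $E_m$ always holds, with $B=\{m+1,\dots,2m\}$.

Let $1\le n\le m$. Fix the $x_{ij}$ with $i>n$ such that $E_n$ holds, and choose $B$ as in \eqref{eq:event}. Fix also the $x_{nj}$ with $j\notin B$. As $w_n^2=0$, we have
$$z_{n-1}=z_n\Big(1+w_n\sum_{j>n}x_{nj}w_j\Big).$$
Let $b\in B$. Then $w_jw_{B\setminus\{b\}}=0$ for every $j\in B$ other than $b$. Hence
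$$\mu\big(w_1\cdots w_{n-1}\,w_{B\setminus\{b\}}\,z_{n-1}\big)=c_b+x_{nb}\,\mu(w_1\cdots w_n\,w_B\,z_n),$$
where $c_b$ depends only on the variables already fixed. The coefficient of $x_{nb}$ is non-zero, and the $n$ variables $x_{nb}$, $b\in B$, are independent. So these $n$ quantities all vanish with probability at most $2^{-n}$. If one of them does not vanish, then $E_{n-1}$ holds. Thus the probability of $E_{n-1}$ is at least $1-2^{-n}$ times that of $E_n$, and the lemma follows.
\end{proof}

\begin{rk}
If $\mu$ extracts the coefficient of $w_1\cdots w_d$, the quantity in Lemma \ref{matrix} is the Pfaffian of the alternating matrix $(x_{ij})$. This matrix thus plays a role analogous to that of the Cassels--Tate pairing in Smith's work \cite{Smith}. Here it arises from the Hecke algebra, and we do not need to identify $\mu$.
\end{rk}

\begin{thebibliography}{99}

\bibitem{AT} E.~Artin and J.~Tate, \textit{Class field theory}, AMS Chelsea, Providence, RI, 2009.

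\bibitem{BM} E.M.~Baruch and Z.~Mao, Central value of automorphic $L$-functions, \textit{Geom. Funct. Anal.} \textbf{17} (2007), 333--384.

\bibitem{BT} A.~Burungale and Y.~Tian, A rank-zero $2$-converse to the Gross--Zagier and Kolyvagin theorem, arXiv:2611.11566.

\bibitem{Carayol86} H.~Carayol, Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert, \textit{Ann. Sci. \'Ecole Norm. Sup.} (4) \textbf{19} (1986), 409--468.

\bibitem{Carayol94} H.~Carayol, Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet, \textit{Contemp. Math.} \textbf{165} (1994), 213--237.

\bibitem{CMM} S.~Charlton, A.~Medvedovsky and P.~Moree, Euler-Kronecker constants of modular forms: beyond Dirichlet $L$-series, arXiv:2412.01803.

\bibitem{CT} Cureton and Thorner, A quasi-Riemann hypothesis for Dedekind zeta functions, Axiom Math preprint, hexagon:2610.00200v2 (2026).

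\bibitem{FSW} C.~Frei, E.~Sofos and M.~Widmer, Some applications of the quasi-Riemann hypothesis to class groups and small generators of number fields, arXiv:2610.18491.

\bibitem{FLHS} N.~Freitas, B.V.~Le Hung and S.~Siksek, Elliptic curves over real quadratic fields are modular, \textit{Invent. Math.} \textbf{201} (2015), 159--206.

\bibitem{FH} S.~Friedberg and J.~Hoffstein, Nonvanishing theorems for automorphic $L$-functions on $\GL(2)$, \textit{Ann. of Math.} (2) \textbf{142} (1995), 385--423.

\bibitem{Goldfeld} D.~Goldfeld, Conjectures on elliptic curves over quadratic fields, \textit{Lecture Notes in Math.} \textbf{751}, Springer, Berlin, 1979, 108--118.

\bibitem{Huppert} B.~Huppert, \textit{Endliche Gruppen I}, Springer, Berlin, 1967.

\bibitem{LO} J.C.~Lagarias and A.M.~Odlyzko, Effective versions of the Chebotarev density theorem, \textit{Algebraic number fields} (Durham, 1975), Academic Press, London, 1977, 409--464.

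\bibitem{Liu} B.~Liu, Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis, arXiv:2610.26835.

\bibitem{Ono} K.~Ono, Nonvanishing of quadratic twists of modular $L$-functions and applications to elliptic curves, \textit{J. Reine Angew. Math.} \textbf{533} (2001), 81--97.

\bibitem{OS} K.~Ono and C.~Skinner, Non-vanishing of quadratic twists of modular $L$-functions, \textit{Invent. Math.} \textbf{134} (1998), 651--660.

\bibitem{OAG} OpenAI, Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves, preprint (2026), \url{https://github.com/openai/math}.

\bibitem{OAQ} OpenAI, The Quasi-Riemann Hypothesis: a zero-free half-plane $\Re s>7/8$, preprint (2026), \url{https://github.com/openai/math}.

\bibitem{Rapoport} M.~Rapoport, Compactifications de l'espace de modules de Hilbert--Blumenthal, \textit{Compositio Math.} \textbf{36} (1978), 255--335.

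\bibitem{Sanov} I.N.~Sanov, Solution of Burnside's problem for exponent $4$, \textit{Leningrad State Univ. Ann. Math. Ser.} \textbf{10} (1940), 166--170.

\bibitem{serre} J.-P.~Serre, Divisibilit\'e de certaines fonctions arithm\'etiques, \textit{Enseignement Math.} \textbf{22} (1976), 227--260.

\bibitem{serreIHES} J.-P.~Serre, Quelques applications du th\'eor\`eme de densit\'e de Chebotarev, \textit{Inst. Hautes \'Etudes Sci. Publ. Math.} \textbf{54} (1981), 323--401.

\bibitem{Sh73} G.~Shimura, On modular forms of half integral weight, \textit{Ann. of Math.} (2) \textbf{97} (1973), 440--481.

\bibitem{Sh78} G.~Shimura, The special values of the zeta functions associated with Hilbert modular forms, \textit{Duke Math. J.} \textbf{45} (1978), 637--679.

\bibitem{Sh87} G.~Shimura, On Hilbert modular forms of half-integral weight, \textit{Duke Math. J.} \textbf{55} (1987), 765--838.

\bibitem{Smith} A.~Smith, The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II, \textit{J. Amer. Math. Soc.} \textbf{39} (2026).

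\bibitem{Smith2} A.~Smith, The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture, arXiv:2503.17619.

\bibitem{Taylor} R.~Taylor, On Galois representations associated to Hilbert modular forms, \textit{Invent. Math.} \textbf{98} (1989), 265--280.

\bibitem{Wa80} J.-L.~Waldspurger, Correspondance de Shimura, \textit{J. Math. Pures Appl.} (9) \textbf{59} (1980), 1--132.

\bibitem{Wa91} J.-L.~Waldspurger, Correspondances de Shimura et quaternions, \textit{Forum Math.} \textbf{3} (1991), 219--307.

\bibitem{Wood} M.M.~Wood, On the probabilities of local behaviors in abelian field extensions, \textit{Compos. Math.} \textbf{146} (2010), 102--128.

\bibitem{Xue} H.~Xue, Proportion of Hecke eigenforms with nonzero central $L$-values II, arXiv:2612.44072.

\bibitem{Zhang} S.~Zhang, Heights of Heegner points on Shimura curves, \textit{Ann. of Math.} (2) \textbf{153} (2001), 27--147.

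\end{thebibliography}
\end{document}
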